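\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\Be}{B^{\mathrm{ext}}}
\newcommand{\Bs}{B^{\mathrm{self}}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{The Vlasov--Poisson system with a self-generated or unbounded magnetic field: propagation of moments and global regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

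\begin{document}
\maketitle

\begin{abstract}
We prove global regularity for the three-dimensional Vlasov--Poisson system coupled, through the Biot--Savart law, to the magnetic field generated by the plasma itself. Every compactly supported $C^1$ datum, with no smallness or symmetry, has a global classical solution, and this is its only bounded weak solution of finite energy. The result follows from a moment estimate for rough magnetic fields. If the field belongs to $L^q_tL^p_x$ with $p\ge\frac{27}{13}$ and $\frac1q+\frac{10}p\le\frac{16}3$, then every bounded weak solution of finite energy conserves energy and propagates all velocity moments of order $k\ge2$. Conservation of energy alone places the self-generated field in this class. The results hold in the whole space and on the torus.
\end{abstract}

\section{Introduction}
Let $\Omega$ be $\R^3$ or $\T^3=\R^3/\mathbb Z^3$. We study the initial value problem
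\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+(E+v\wedge B)\cdot\nabla_vf=0,\qquad f(0)=f^{in}\ge0,\\
&E=\gamma K\star\rho,\qquad B=\Be+\kappa\Bs,\qquad \Bs(t,x)=\int_\Omega J(t,y)\wedge K(x-y)\,dy,\\
&\rho=\int_{\R^3}f\,dv,\qquad J=\int_{\R^3}vf\,dv,
\end{aligned}
\right.
\end{equation}
for a distribution of particles $f(t,x,v)$, with $x\in\Omega$ and $v\in\R^3$. Here $K=-\nabla G$, where $G$ is the Green function of $-\Delta$ on $\Omega$, so that $K(x)=x/(4\pi|x|^3)$ in the whole space. The sign $\gamma=\pm1$, the constant $\kappa\in\R$ and the external field $\Be(t,x)$ are given.

For $\kappa=0$ this is the Vlasov--Poisson system with an applied magnetic field. For $\gamma=1$ and $\kappa=c^{-2}$ the plasma also feels the field of its own current. In $\R^3$ the fields then satisfy
\[
\dv E=\rho,\qquad \curl E=0,\qquad \dv\Bs=0,\qquad \curl\Bs=J+\partial_tE .
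\]
These are Maxwell's equations without Faraday induction. They form the quasistatic model, which is the first order approximation in the hierarchy of Raviart and Sonnendr\"ucker \cite{RS}.

When $B=0$, weak solutions go back to Arsenev \cite{Ar}. Global classical solutions were obtained by Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sc} through the characteristics, and by Lions and Perthame \cite{LP} through velocity moments. Pallard \cite{Pa} reached all moments of order $k>2$ in $\R^3$. Wang \cite{Wa} recently derived the bound $\rho\in L^2_{t,x}$ from Serre's compensated integrability \cite{Se18,Se19}. He deduced conservation of energy for weak solutions, as well as propagation of moments of order $k>2$ on the torus.

With an applied field, Rege propagated moments for constant $B$ \cite{Re21} and then for $B=B(t)$ \cite{Re23}, leaving inhomogeneous fields open. Ben-Porat, Gagnebin, Iacobelli and Junn\'e \cite{BGIJ} treated such fields in dimension two, and in dimension three for a screened interaction and small data. The closest result to ours is due to Wu \cite{Wu}. By inserting radial weights in Wang's argument, he propagates all moments of order $k>2$ for prescribed gyroscopic forces that are bounded in $x$. This covers $B\in L^1_tL^\infty_x$.

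Less is known when Newtonian particles generate their own magnetic field. Models of this type are used in numerical plasma physics \cite{BMS}. Seehafer \cite{See} studied several related systems, obtaining local, weak or small solutions. A recent preprint \cite{OA} establishes global regularity for the relativistic Vlasov--Maxwell system, in which speeds are bounded by $c$. In \eqref{sys}, by contrast, the magnetic force between two particles can exceed the Coulomb force by the unbounded factor $|\kappa||v||v'|$. We know of no earlier proof of global regularity for \eqref{sys} with $\kappa\ne0$ and general data.

The difficulty is that the energy only gives $J\in L^{5/4}$ and $\Bs\in L^{15/7}$. These bounds do not make the force density $J\wedge\Bs$ integrable, whereas the arguments of \cite{Wa,Wu} start from an integrable force. We therefore apply Serre's inequality separately to each dyadic shell of speeds. The magnetic force moves no particle from one shell to another, and its effect within a shell can be absorbed by the norm being estimated. The resulting bounds deteriorate as the speed grows and cannot be summed. They are nevertheless strong enough to control the Coulomb interaction between two shells, provided the field lies in $L^p_x$ with $p\ge\frac{27}{13}$. Since $\frac{27}{13}<\frac{15}7$, this includes the self-generated field.

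The results are stated in Section~\ref{sec:res}, and Section~\ref{sec:prel} collects the tools. Section~\ref{sec:mom} proves the moment estimate. Its two main steps are the bound on the density of a shell in Subsection~\ref{ss:dens} and the bound on the interaction of two shells in Subsection~\ref{ss:int}. Uniqueness and regularity are proved in Section~\ref{sec:add}, and weak solutions are constructed in the Appendix.

\section{Results}\label{sec:res}
We write $\vv=(1+|v|^2)^{1/2}$. The moments and the energy are
\[
M_k(t)=\iint\vv^kf(t)\,dx\,dv,\qquad
\mathcal E(t)=\frac12\iint|v|^2f(t)\,dx\,dv+\frac\gamma2\norm{E(t)}_2^2 .
\]
The external field is subject to the following assumption, which involves no derivative.

\begin{hypothesis}\label{hyp}
$\Be=B_0+B_1$, with $B_0\in L^1(0,T;L^\infty(\Omega))$ and $B_1\in L^q(0,T;L^p(\Omega))$, where
\begin{equation}\label{adm}
\frac{27}{13}\le p\le\infty,\qquad 1\le q<\infty,\qquad \frac1q+\frac{10}p\le\frac{16}3 .
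\end{equation}
We set $\beta(t)=\int_0^t\big(\norm{B_0(s)}_\infty+\norm{B_1(s)}_p^q\big)\,ds$.
\end{hypothesis}

\begin{definition}\label{def}
A \emph{weak solution} of \eqref{sys} on $[0,T]$ is a weakly-$*$ continuous map $t\mapsto f(t)\in L^\infty(\Omega\times\R^3)$ such that $f\ge0$, $f(0)=f^{in}$,
\[
\cK:=\sup_{0\le t\le T}\big(\norm{f(t)}_\infty+M_2(t)\big)<\infty,
\]
and $\partial_tf+\dv_x(vf)+\dv_v\big((E+v\wedge B)f\big)=0$ in the sense of distributions, with $E$ and $B$ given by \eqref{sys}.
\end{definition}

The solution is not required to be renormalized, or to be a limit of smooth solutions.

\subsection{Main results}
\begin{theorem}[Propagation of moments]\label{th:mom}
Assume Hypothesis~\ref{hyp}, and let $f$ be any weak solution of \eqref{sys} on $[0,T]$. Then $M_0$ and $\mathcal E$ are constant. If $k\ge2$ and $M_k(0)<\infty$, then $M_k$ is bounded on $[0,T]$. More precisely,
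\begin{align}
M_k(t)&\le M_k(0)\exp\big(C(1+t+\beta(t))\big)&&\text{if }2\le k\le3,\label{low}\\
M_k(t)&\le M_k(0)\exp\Big(C\big(1+t\sup_{[0,t]}M_3^{1/3}\big)\Big)&&\text{if }k>3,\label{high}
\end{align}
where $C$ depends only on $k,\kappa,p,q$, $\sup_t\norm{f(t)}_\infty$ and $M_2(0)$.
\end{theorem}

\begin{theorem}[Global regularity]\label{th:reg}
Let $\kappa\in\R$ and $\gamma=\pm1$. Assume that $\Be$ and $\nabla_x\Be$ are continuous and bounded on $[0,T]\times\Omega$ for every $T$. For every nonnegative $f^{in}\in C^1_c(\Omega\times\R^3)$, system \eqref{sys} has a classical solution
\[
f\in C^1([0,\infty)\times\Omega\times\R^3),
\]
whose support is bounded on bounded time intervals. Every weak solution with datum $f^{in}$ coincides with $f$.
\end{theorem}

\begin{remark}
Condition \eqref{adm} allows $q=1$ when $p\ge\frac{30}{13}$, and $q=2$ when $p\ge\frac{27}{13}\approx2.08$. For example, $\Be$ may have singularities $|x-x(t)|^{-\sigma}$, $\sigma<\frac{13}9$, that move along arbitrary paths. Theorem~\ref{th:mom} thus goes beyond the bounded fields of \cite{Re21,Re23,Wu} even when $\kappa=0$.
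\end{remark}

\begin{remark}
We do not claim that \eqref{adm} is optimal, and we do not reach general fields of finite magnetic energy ($p=2$). The Darwin and Poisswell models are not covered either, because they contain an inductive electric field, which does work on the particles.
\end{remark}

\subsection{Additional results}
The next three statements complete the Cauchy theory, and they enter the proof of Theorem~\ref{th:reg}. The first is obtained by the standard method of \cite{Ar}; see also \cite{See}.

\begin{proposition}[Existence]\label{pr:ex}
Assume Hypothesis~\ref{hyp} for every $T$. Let $0\le f^{in}\in L^\infty$ with $M_2(0)<\infty$. Then there exists $f$ which is a weak solution on every interval $[0,T]$ and satisfies $\norm{f(t)}_\infty\le\norm{f^{in}}_\infty$.
\end{proposition}

\begin{proposition}[Bounded velocities]\label{pr:supp}
Assume Hypothesis~\ref{hyp}, and suppose that $f^{in}$ vanishes for $|v|>P_0$, where $P_0>0$. For every weak solution on $[0,T]$, the number $A=\sup_t\norm{E(t)}_\infty$ is finite, and $f(t)$ vanishes for $|v|>P_0+At$. In particular $\rho$ and $J$ are bounded on $[0,T]\times\Omega$.
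\end{proposition}

\begin{theorem}[Uniqueness]\label{th:uniq}
Let $\Be\in L^\infty(0,T;W^{1,\infty}(\Omega))$, and let $0\le f^{in}\in L^1\cap L^\infty$ vanish for large $|v|$. Then \eqref{sys} has exactly one weak solution on $[0,T]$.
\end{theorem}

\section{Preliminaries}\label{sec:prel}
On the torus, $|x|$ denotes the distance to the origin. In both geometries $|K(x)|\le C|x|^{-2}$ and $|\nabla K(x)|\le C|x|^{-3}$. We put
\[
\mathcal Ih=|\cdot|^{-2}\star h,\qquad \mu(r)=r\log(e+1/r).
\]
The function $\mu$ is increasing and concave, $\mu(r)\ge r$, and $\int_0^1dr/\mu(r)=\infty$.

The following inequalities are classical. The first is the usual kinetic interpolation \cite{LP}, and the second is the Hardy--Littlewood--Sobolev inequality. The last two follow by splitting the integrals into a near and a far region.

\begin{lemma}\label{le:class}
For $g=g(x,v)\ge0$, $h=h(x)\ge0$, $0\le\ell<k$ and $1<r<3$,
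\begin{align}
\Big\lVert\int|v|^\ell g\,dv\Big\rVert_{\frac{k+3}{\ell+3}}&\le C\norm{g}_\infty^{\frac{k-\ell}{k+3}}\Big(\iint|v|^kg\Big)^{\frac{\ell+3}{k+3}},\label{interp}\\
\norm{\mathcal Ih}_{\frac{3r}{3-r}}&\le C\norm{h}_r,\label{hls}\\
\norm{\mathcal Ih}_\infty&\le C\norm{h}_1^{1/3}\norm{h}_\infty^{2/3},\label{linf}\\
\int|K(x-y)-K(x'-y)|\,h(y)\,dy&\le C\big(\norm{h}_1+\norm{h}_\infty\big)\,\mu(|x-x'|).\label{loglip}
\end{align}
\end{lemma}

For a weak solution, \eqref{interp} bounds $\rho$ in $L^1\cap L^{5/3}$ and $J$ in $L^1\cap L^{5/4}$. We apply \eqref{hls} with $r=\frac65$ and with $r=\frac{27}{22}<\frac54$. This gives, at each time,
\begin{equation}\label{fields}
\norm{E}_2^2\le CM_0^{7/6}\norm{f}_\infty^{1/3}M_2^{1/2},\qquad \norm{\Bs}_{27/13}\le C(\cK).
\end{equation}
The second bound is the only property of $\Bs$ used in the proof of Theorem~\ref{th:mom}.

Our main tool is Serre's inequality \cite[Theorem 2.3]{Se18}. Let $S$ be a bounded, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\R^4$, whose row-wise divergence $\Div S$ is integrable. Then
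\begin{equation}\label{serre}
\int_{\R^4}(\det S)^{1/3}\le C\norm{\Div S}_1^{4/3}.
\end{equation}
We need a form that separates the time variable from the space variables.

\begin{lemma}\label{le:serre}
Write $\Div_{t,x}S=(d_0,d')\in\R\times\R^3$. If $\norm{d_0}_1\le\alpha_0$ and $\norm{d'}_1\le\alpha_1$, with $\alpha_0,\alpha_1>0$, then
\[
\int_{\R^4}(\det S)^{1/3}\le C\alpha_0^{1/3}\alpha_1 .
\]
\end{lemma}
\begin{proof}
Let $D=\operatorname{diag}(\lambda,1,1,1)$. The tensor $DS(t/\lambda,x)D$ has divergence $(\lambda d_0,d')(t/\lambda,x)$ and determinant $\lambda^2\det S(t/\lambda,x)$. By \eqref{serre},
\[
\lambda^{5/3}\int(\det S)^{1/3}\le C(\lambda^2\alpha_0+\lambda\alpha_1)^{4/3}.
\]
Take $\lambda=\alpha_1/\alpha_0$.
\end{proof}

The next lemma is due to Wang \cite{Wa}. We recall its short proof.

\begin{lemma}\label{le:det}
Let $0\le g(v)\le F$ have compact support, and set $n=\int g\,dv$. Then
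\[
\det\int\binom1v\otimes\binom1v\,g\,dv\ge cF^{-2}n^6 .
\]
\end{lemma}
\begin{proof}
We may assume $n>0$. Let $\bar v$ and $\Sigma$ be the mean and the covariance matrix of the probability density $g/n$. Then $\Sigma$ is positive definite, and the determinant equals $n^4\det\Sigma$. The function $(v-\bar v)\cdot\Sigma^{-1}(v-\bar v)$ has mean $3$. Hence at least half of the mass lies in the ellipsoid where this function is at most $6$. This ellipsoid has volume $C\sqrt{\det\Sigma}$, so $n\le CF\sqrt{\det\Sigma}$.
\end{proof}

Finally, we record the balance laws satisfied by weak solutions.

\begin{lemma}\label{le:bal}
Assume Hypothesis~\ref{hyp}. Let $f$ be a weak solution, let $\psi\in C_c^\infty([0,T]\times\R^3_v)$, and let $\varphi\in C^\infty(\Omega)$ be bounded with bounded gradient. For $0\le t_0\le t_1\le T$,
\begin{equation}\label{bal}
\Big[\iint\varphi\psi f\Big]_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\iint\Big(\varphi\,\partial_t\psi+\psi\,v\cdot\nabla_x\varphi+\varphi\,(E+v\wedge B)\cdot\nabla_v\psi\Big)f .
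\end{equation}
If $\psi$ is radial in $v$, the magnetic term vanishes.
\end{lemma}
\begin{proof}
For compactly supported $\varphi$, this follows from the weak formulation and the continuity in time. Now $\int_{|v|\le L}f\,dv$ is bounded in $L^1\cap L^\infty(\Omega)$ for each $L$. By \eqref{fields} and Hypothesis~\ref{hyp}, its product with $|E|+|B|$ is integrable on $(0,T)\times\Omega$. A cutoff in $x$ can therefore be removed by dominated convergence. The last assertion holds because $(v\wedge B)\cdot v=0$.
\end{proof}

\section{Proof of propagation of moments}\label{sec:mom}
In this section $f$ is a weak solution and Hypothesis~\ref{hyp} holds. Until Subsection~\ref{ss:all}, constants may depend on $\cK,\kappa,p,q$ and on the order $k$ of the moment, but on nothing else.

\subsection{Decomposition into shells}
For $j\ge0$ let $u_j=2^j$, and define
\[
S_0=\{|v|<1\},\qquad S_j=\{u_{j-1}\le|v|<u_j\}\quad(j\ge1).
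\]
Fix an interval $I=[t_0,t_1]\subset[0,T]$, and set
\[
\rho_j=\int_{S_j}f\,dv,\qquad m_j(t)=\int_\Omega\rho_j(t,x)\,dx,\qquad a_j=\sup_{t\in I}m_j(t).
\]
A star denotes the sum over three neighbouring shells. For instance $a_j^*=a_{j-1}+a_j+a_{j+1}$, with $a_{-1}=0$. The moment $M_k(t)$ is comparable to $\sum_ju_j^km_j(t)$, and Definition~\ref{def} gives
\begin{equation}\label{basic}
\rho_j^*\le Cu_j^3,\qquad a_j^*\le Cu_j^{-2}.
\end{equation}
We choose smooth radial functions $0\le\chi_j\le1$, equal to $1$ on $S_j$ and supported in $S_{j-1}\cup S_j\cup S_{j+1}$, with $|\nabla\chi_j|\le C/u_j$.

\subsection{A space-time estimate for the density of a shell}\label{ss:dens}
\begin{proposition}\label{pr:dens}
Suppose that $|I|\le1$ and $\beta(t_1)-\beta(t_0)\le1$. Then, for all $j\ge0$,
\begin{equation}\label{dens}
\norm{\rho_j}_{L^2(I\times\Omega)}\le C\,u_j^{27/28}\,(a_j^*)^{5/14}.
\end{equation}
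\end{proposition}

\begin{proof}
Write $u=u_j$, $\chi=\chi_j$ and $a=a_j^*$. We may assume $a>0$. Put
\[
n=\int\chi f\,dv,\qquad R=\norm{n}_{L^2(I\times\Omega)},\qquad \Lambda=a^{5/7}u^{27/14}.
\]
Since $\rho_j\le n\le\rho_j^*$, the number $R$ is finite, and it suffices to prove $R^2\le C\Lambda$.

\smallskip\noindent\emph{First step: the tensor of the shell.} Consider
\[
S(t,x)=\int\binom1v\otimes\binom1v\,\chi f\,dv .
\]
By Lemma~\ref{le:det}, $(\det S)^{1/3}\ge cn^2$. Test the equation with $\chi$ and with $v\chi$. As $\chi$ is radial, $\Div_{t,x}S=(d_0,d')$ with
\[
d_0=\int(E\cdot\nabla\chi)f\,dv,\qquad
d'=\int\big((E+v\wedge B)\chi+v\,(E\cdot\nabla\chi)\big)f\,dv .
\]
For $t\in I$, \eqref{fields} and \eqref{basic} give $\int|E|\rho_j^*\,dx\le\norm{E}_2\norm{\rho_j^*}_2\le Ca^{1/2}u^{3/2}$. Therefore
\begin{equation}\label{div}
\norm{d_0(t)}_1\le Ca^{1/2}u^{1/2},\qquad
\norm{d'(t)}_1\le Ca^{1/2}u^{3/2}+Cu\int_\Omega n|B|\,dx .
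\end{equation}

\smallskip\noindent\emph{Second step: compensated integrability on short time slices.} Let $\delta=(a/u)^{1/2}$. By \eqref{basic}, $\delta u\le C$. The point of this choice is that a mass of at most $Ca$ enters or leaves the shell during a time $\delta$.

Let $I'\subset I$ be an interval of length at most $\delta$. Take $\theta\in C_c^\infty(\operatorname{int}I')$ with $0\le\theta\le1$ and $\norm{\theta'}_1\le2$. Take also $\varphi\in C_c^\infty(\R^3)$ with $0\le\varphi\le1$ and $|\nabla\varphi|\le C$, chosen as follows. If $\Omega=\R^3$, then $\varphi=1$ on a large ball. If $\Omega=\T^3$, we extend $S$ periodically and fix $\varphi$ equal to $1$ on the unit cube. We have
\[
\Div(\theta\varphi S)=\theta\varphi\Div S+\theta'\varphi\int\binom1v\chi f\,dv+\theta\int\binom1v(v\cdot\nabla\varphi)\,\chi f\,dv .
\]
By \eqref{div}, the $L^1$ norm of the first component is at most
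\[
C\big(\delta a^{1/2}u^{1/2}+a+\delta ua\big)\le Ca .
\]
The $L^1$ norm of the other three components is at most
\[
C\Big(\delta a^{1/2}u^{3/2}+u\int_{I'}\!\int_\Omega n|B|+ua+\delta u^2a\Big)\le Cu\Big(a+\int_{I'}\!\int_\Omega n|B|\Big).
\]
We apply Lemma~\ref{le:serre} to $\theta\varphi S$. Then we let $\theta\to1$ on $I'$, and also $\varphi\to1$ if $\Omega=\R^3$. By Fatou's lemma,
\[
\int_{I'}\!\int_\Omega n^2\le Ca^{1/3}u\Big(a+\int_{I'}\!\int_\Omega n|B|\Big).
\]
The interval $I$ splits into at most $1+\delta^{-1}\le C\delta^{-1}$ such intervals. Summing over them, we find
\begin{equation}\label{R}
R^2\le Ca^{5/6}u^{3/2}+Ca^{1/3}u\int_I\!\int_\Omega n|B| .
\end{equation}
Since $a\le C$ and $u\ge1$, the first term is at most $C\Lambda$.

\smallskip\noindent\emph{Third step: absorbing the magnetic force.} The field $B$ is the sum of $B_0$, $B_1$ and $\kappa\Bs$. Each of these three fields, call it $b$, satisfies $\norm{b}_{L^q(I;L^p)}\le C$ for its own pair $(p,q)$ obeying \eqref{adm}. For $B_0$ the pair is $(\infty,1)$. For $\kappa\Bs$ it is $(\frac{27}{13},\frac{27}{14})$, by \eqref{fields}.

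Because $|I|\le1$, we may replace $q$ by $\min(q,p')$, where $p'$ is the conjugate exponent of $p$. This preserves \eqref{adm}, since $\frac1{p'}+\frac{10}p=1+\frac9p\le\frac{16}3$. Then $s=1-\frac1q$ lies in $[0,\frac1p]$, and
\[
\norm{n}_{p'}\le\norm{n}_1^{1-\frac1p-s}\,\norm{n}_2^{2s}\,\norm{n}_\infty^{\frac1p-s}.
\]
By H\"older's inequality in $x$ and in $t$,
\[
a^{1/3}u\int_I\!\int_\Omega n|b|\le C\,a^{\frac43-\frac1p-s}\,u^{1+\frac3p-3s}\,R^{2s}
=C\,(au^2)^{e_1}\,u^{e_2}\,\Lambda^{1-s}R^{2s},
\]
where
\[
e_1=\frac{13}{21}-\frac1p-\frac{2s}7\ge\frac{13}{21}-\frac9{7p}\ge0,\qquad
e_2=\frac12\Big(\frac1q+\frac{10}p-\frac{16}3\Big)\le0 .
\]
The two signs are exactly the conditions in \eqref{adm}. Together with \eqref{basic}, they give $(au^2)^{e_1}u^{e_2}\le C$. Since $s<\frac12$, Young's inequality bounds the contribution of $b$ to \eqref{R} by $\frac16R^2+C\Lambda$. We add the three contributions and use $R<\infty$ to conclude that $R^2\le C\Lambda$.
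\end{proof}

\subsection{Control of the interaction between two shells}\label{ss:int}
Define the symmetric quantities
\[
W_{ij}=\int_I\iint_{\Omega\times\Omega}\frac{\rho_i(t,x)\,\rho_j(t,y)}{|x-y|^2}\,dx\,dy\,dt .
\]
We use the next lemma with $i\le j$, so that the slower shell is the one that creates the field.

\begin{lemma}\label{le:W}
Under the assumptions of Proposition~\ref{pr:dens},
\begin{equation}\label{W1}
W_{ij}\le C|I|^{1/3}\,u_i^{19/28}u_j^{9/28}\,(a_i^*)^{3/14}(a_j^*)^{11/14}.
\end{equation}
On an arbitrary interval $I$,
\begin{equation}\label{W2}
W_{ij}\le C|I|\,\big(\sup_IM_3\big)^{1/3}\,u_i\,a_j .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{hls} with $r=2$, and by interpolation,
\[
\int_\Omega\rho_j\,\mathcal I\rho_i\le C\norm{\rho_i}_2\norm{\rho_j}_{6/5}\le C\norm{\rho_i}_2\,\norm{\rho_j}_2^{1/3}a_j^{2/3}.
\]
We use H\"older's inequality in time with exponents $2,6,3$, followed by \eqref{dens}. This gives
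\[
W_{ij}\le C|I|^{1/3}\,u_i^{27/28}(a_i^*)^{5/14}\,u_j^{9/28}(a_j^*)^{11/14}.
\]
The energy bound in \eqref{basic} yields $(a_i^*)^{5/14}\le C(a_i^*)^{3/14}u_i^{-2/7}$, and \eqref{W1} follows.

For \eqref{W2}, we use \eqref{linf} and \eqref{basic} to write $\norm{\mathcal I\rho_i}_\infty\le Cm_i^{1/3}u_i^2\le CM_3^{1/3}u_i$.
\end{proof}

\subsection{Propagation of moments on a short interval}
\begin{proposition}\label{pr:short}
Let $k\ge2$. There are $\tau\in(0,1]$ and $C$ with the following property. Suppose that $M_k(t_0)<\infty$ and that one of these conditions holds:
\begin{itemize}
\item[\rm(i)] $k\le3$, $|I|\le\tau$ and $\beta(t_1)-\beta(t_0)\le1$;
\item[\rm(ii)] $k>3$ and $|I|\,(\sup_IM_3)^{1/3}\le\tau$.
\end{itemize}
Then
\begin{equation}\label{short}
\sup_IM_k+\int_I\iint\vv^{k-1}f\;\mathcal I\rho\;dx\,dv\,dt\le CM_k(t_0).
\end{equation}
\end{proposition}

\begin{proof}
We do not yet know that the left side is finite, so we truncate the weight. For $L\ge1$ let $w_j=\min(u_j^k,Lu_j)$. Then
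\begin{equation}\label{weights}
2w_j\le w_{j+1}\le2^kw_j .
\end{equation}
Set
\[
\mathcal A=\sum_jw_ja_j,\qquad \mathcal W=\sum_{i,j}\frac{w_j}{u_j}\,W_{ij}.
\]
By \eqref{basic}, $\mathcal A\le CL\sum_ju_j^{-1}<\infty$. All the constants below are independent of $L$.

Apply \eqref{bal} with $\varphi=1$ and $\psi=\chi_j$. The magnetic term vanishes, and $|E|\le C\sum_i\mathcal I\rho_i$. Hence
\[
a_j\le m_j^*(t_0)+\frac C{u_j}\sum_{|l-j|\le1}\sum_iW_{il}.
\]
Multiplying by $w_j$ and summing, we obtain from \eqref{weights}
\begin{equation}\label{AW}
\mathcal A\le CM_k(t_0)+C\mathcal W .
\end{equation}
The sequence $w_j/u_j$ is nondecreasing and $W_{ij}=W_{ji}$, so
\[
\mathcal W\le2\sum_{i\le j}\frac{w_j}{u_j}\,W_{ij}.
\]

In case (i) we have $w_j/w_i\le(u_j/u_i)^3$ for $i\le j$. By \eqref{W1},
\begin{align*}
\frac{w_j}{u_j}W_{ij}
&\le C\tau^{1/3}\Big(\frac{u_i}{u_j}\Big)^{19/28}\Big(\frac{w_j}{w_i}\Big)^{3/14}(w_ia_i^*)^{3/14}(w_ja_j^*)^{11/14}\\
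&\le C\tau^{1/3}\,2^{-(j-i)/28}\,\big(w_ia_i^*+w_ja_j^*\big).
\end{align*}
In case (ii), \eqref{W2} gives
\[
\frac{w_j}{u_j}W_{ij}\le C\tau\,2^{-(j-i)}\,w_ja_j .
\]
In both cases we sum a geometric series and find $\mathcal W\le C\tau^{1/3}\mathcal A$. For small $\tau$, the last term of \eqref{AW} is then absorbed by the left side, and
\[
\mathcal A+\mathcal W\le CM_k(t_0).
\]
Letting $L\to\infty$, monotone convergence gives \eqref{short}.
\end{proof}

\subsection{Conservation of mass and energy}
The interval $[0,T]$ is a finite union of intervals satisfying (i). Taking $k=2$ in \eqref{short}, we get
\begin{equation}\label{work}
\int_0^T\!\!\iint\vv f\;\mathcal I\rho\;dx\,dv\,dt<\infty .
\end{equation}
In particular $\vv|E|f$ is integrable.

Let $\zeta\in C_c^\infty(\R^3)$ be radial and equal to $1$ near the origin. In \eqref{bal} we take first $\psi=\zeta(v/L)$, and then $\psi=\frac12|v|^2\zeta(v/L)$ with $\varphi=1$. As $L\to\infty$, dominated convergence gives the conservation of mass, the equation $\partial_t\rho+\dv J=0$ in time-integrated form, and
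\begin{equation}\label{kin}
\Big[\frac12\iint|v|^2f\Big]_0^t=\int_0^t\!\int_\Omega J\cdot E .
\end{equation}

Let $\eta_\varepsilon$ be a standard even mollifier in $x$, and put $E_\varepsilon=\eta_\varepsilon\star E$. By the continuity equation, $E_\varepsilon$ is Lipschitz in time with values in $L^2$, and
\[
\partial_tE_\varepsilon=-\gamma\,\mathcal Q(\eta_\varepsilon\star J),
\]
where $\mathcal Q$ is the orthogonal projection onto gradients. Since $E_\varepsilon$ is a gradient,
\[
\Big[\frac\gamma2\norm{E_\varepsilon}_2^2\Big]_0^t=-\int_0^t\!\int_\Omega J\cdot(\eta_\varepsilon\star\eta_\varepsilon\star E).
\]
We have $\eta_\varepsilon\star\eta_\varepsilon\star|\cdot|^{-2}\le C|\cdot|^{-2}$ uniformly in $\varepsilon$. The integrand is thus dominated by $C|J|\,\mathcal I\rho$, which is integrable by \eqref{work}. Letting $\varepsilon\to0$ and adding \eqref{kin}, we obtain $\mathcal E(t)=\mathcal E(0)$.

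\subsection{Propagation of moments for all time}\label{ss:all}
By the conservation laws and \eqref{fields}, $M_2(t)\le C+CM_2(t)^{1/2}$, where $C$ depends only on $M_2(0)$ and $\sup_t\norm{f(t)}_\infty$. So $\cK$ is controlled by these two quantities, and our constants have the dependence stated in Theorem~\ref{th:mom}.

Let $2\le k\le3$. Divide $[0,t]$ into $N\le1+t/\tau+\beta(t)$ intervals on each of which the continuous function $s\mapsto s/\tau+\beta(s)$ increases by at most $1$. These intervals satisfy (i). Iterating \eqref{short} gives $M_k(t)\le C^NM_k(0)$, which is \eqref{low}.

Now let $k>3$. Then $M_3(0)\le M_k(0)<\infty$, so $M_3$ is bounded by \eqref{low}. We divide $[0,t]$ into $N\le1+\tau^{-1}t\sup_{[0,t]}M_3^{1/3}$ intervals satisfying (ii). The same iteration gives \eqref{high}. This proves Theorem~\ref{th:mom}.\qed

\section{Proof of uniqueness and regularity}\label{sec:add}

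\subsection{Proof of the bound on velocities}
We prove Proposition~\ref{pr:supp}. By Theorem~\ref{th:mom}, $M_7$ is bounded on $[0,T]$. By \eqref{interp}, $\rho$ is then bounded in $L^1\cap L^{10/3}$. Since $|x|^{-2}$ is locally in $L^{10/7}$ and is bounded away from the origin, $A=\sup_t\norm{E(t)}_\infty$ is finite.

Let $h$ be smooth, bounded and nondecreasing, equal to $0$ on $(-\infty,0]$ and positive on $(0,\infty)$. The radial function $\psi_0(t,v)=h(|v|-P_0-At)$ satisfies
\[
\partial_t\psi_0+E\cdot\nabla_v\psi_0\le0 .
\]
Use \eqref{bal} with $\varphi=1$ and $\psi=\psi_0\,\zeta(v/L)$, where $0\le\zeta\le1$. The derivative of the cutoff contributes $O(1/L)$. Letting $L\to\infty$, we find
\[
\iint\psi_0(t)f(t)\le\iint\psi_0(0)f^{in}=0 .
\]
Thus $f(t)$ vanishes for $|v|>P_0+At$.\qed

\subsection{Proof of uniqueness}\label{ss:uniq}
We prove Theorem~\ref{th:uniq}. Existence follows from Proposition~\ref{pr:ex}, after extending $\Be$ by zero for $t>T$. For uniqueness we compare characteristics, in the manner of Dobrushin \cite{Do} and Loeper \cite{Lo}. On the torus, all functions are lifted periodically.

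Let $f$ be a weak solution. By Proposition~\ref{pr:supp}, $\rho$ and $J$ are bounded in $L^1\cap L^\infty$. Hence $E$ and $\Bs$ are bounded, and they have modulus of continuity $C\mu$ in $x$ by \eqref{loglip}. Their gradients are bounded in $L^2$. Put $z=(x,v)$. The vector field $b(t,z)=(v,E+v\wedge B)$ is divergence free, grows at most linearly, and satisfies
\begin{equation}\label{osg}
|b(t,z)-b(t,z')|\le C_P\,\mu(|z-z'|)\qquad\text{for }|v|,|v'|\le P .
\end{equation}
Along its integral curves, the speed changes at a rate of at most $A$. By Osgood's lemma, $b$ has a unique flow $Z(t;s,z)=(X,V)$. This flow preserves Lebesgue measure, being the locally uniform limit of the flows of the mollified fields. Bounded solutions of the linear transport equation with field $b$ are unique \cite[Theorem II.2]{DL}. Therefore
\begin{equation}\label{lag}
f(t,z)=f^{in}(Z(0;t,z)).
\end{equation}

Let $f_1,f_2$ be two weak solutions with datum $f^{in}$. Denote their vector fields by $b_1,b_2$, and their flows from time $0$ by $Z_i=(X_i,V_i)$. On the support of $f^{in}$, both $V_1$ and $V_2$ stay in a ball of some radius $P$. Set
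\[
D(t)=\int|Z_1(t,z)-Z_2(t,z)|\,f^{in}(z)\,dz .
\]
We write $b_1(Z_1)-b_2(Z_2)=\big(b_1(Z_1)-b_1(Z_2)\big)+(b_1-b_2)(Z_2)$. By \eqref{osg} and \eqref{lag},
\[
D'\le C\int\mu(|Z_1-Z_2|)f^{in}\,dz+C\int_\Omega\big(|E_1-E_2|+|\Bs_1-\Bs_2|\big)\rho_{f_2}\,dx ,
\]
where $\rho_{f_2}$ is the density of $f_2$. Using \eqref{lag} again,
\[
\big(|E_1-E_2|+|\Bs_1-\Bs_2|\big)(x)\le C\int\Big(|K(x-X_1)-K(x-X_2)|+|V_1-V_2|\,|K(x-X_2)|\Big)f^{in}\,dz .
\]
Integrate this against $\rho_{f_2}(x)\,dx$. By \eqref{loglip} and \eqref{linf}, the result is at most $C\int\mu(|Z_1-Z_2|)f^{in}\,dz$. Jensen's inequality now gives $D'\le C\mu(D)$. Since $D(0)=0$, Osgood's lemma shows that $D=0$, and so $f_1=f_2$.\qed

\subsection{Proof of global regularity}
We prove Theorem~\ref{th:reg}. By Proposition~\ref{pr:ex} and Theorem~\ref{th:uniq}, there is a unique global weak solution $f$. Fix $T>0$. On $[0,T]$ the solution is given by \eqref{lag} and has bounded speeds, hence bounded support. It remains to show that it is $C^1$.

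Integrating the differential inequality that follows from \eqref{osg}, we find $\alpha\in(0,1)$ such that
\[
|Z(0;t,z)-Z(0;t,z')|\le C|z-z'|^\alpha
\]
for $t\le T$, $|z-z'|\le1$ and velocities in a fixed ball. We also have $Z(0;t,z)=Z(0;t',Z(t';t,z))$ and $|Z(t';t,z)-z|\le C|t-t'|$. Thus $Z(0;t,z)$ is H\"older continuous in $(t,z)$.

Since $f^{in}$ is Lipschitz, \eqref{lag} shows that $f$ is H\"older continuous. So $\rho$ and $J$ belong to $C^\alpha([0,T]\times\Omega)$ and have compact support. By interpolation, they are continuous in time with values in $C^{\alpha/2}(\Omega)\cap L^1(\Omega)$. The Schauder estimate
\[
\norm{K\star g}_{C^1}\le C\big(\norm{g}_{C^{\alpha/2}}+\norm{g}_1\big)
\]
then shows that $E$, $\Bs$ and their spatial gradients are continuous on $[0,T]\times\Omega$. Hence $b$ and $\nabla_zb$ are continuous, and the flow is $C^1$ in all its variables. By \eqref{lag}, $f$ is $C^1$, and it solves \eqref{sys} pointwise.\qed

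\section{Appendix}
We prove Proposition~\ref{pr:ex}.

\smallskip\noindent\emph{Approximation.} Replace $K$ by $K_\varepsilon=\eta_\varepsilon\star\eta_\varepsilon\star K$ in the definitions of both $E$ and $\Bs$. Replace $\Be$ by space-time mollifications, which converge to it in $L^1_{loc}$. Replace $f^{in}$ by smooth compactly supported data with values in $[0,\norm{f^{in}}_\infty]$, which converge to it in $L^1(\vv^2dx\,dv)$.

In the regularized system, the electric field is bounded by $\norm{K_\varepsilon}_\infty M_0$ and the magnetic field does not change speeds. On $[0,T]$, velocities therefore stay in a ball that depends only on $\varepsilon$ and $T$. On that ball all the kernels are smooth and bounded, and the usual fixed point argument \cite{Do} gives a global smooth solution $f_\varepsilon$. This solution conserves its $L^1$ and $L^\infty$ norms, as well as
\[
\frac12\iint|v|^2f_\varepsilon+\frac\gamma2\norm{\eta_\varepsilon\star K\star\rho_\varepsilon}_2^2 .
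\]
By \eqref{fields}, its second moment is bounded uniformly in $t$ and $\varepsilon$. Its electric field is then uniformly bounded in $L^2$, and its self-generated magnetic field in $L^{27/13}$.

\smallskip\noindent\emph{Passage to the limit.} For $\phi\in C_c^\infty(\Omega\times\R^3)$, the equation shows that the functions $t\mapsto\iint\phi f_\varepsilon(t)$ are equicontinuous on bounded intervals. Along a subsequence, $f_\varepsilon(t)\rightharpoonup f(t)$ weakly-$*$ for every $t$. The limit is weakly-$*$ continuous in time, has datum $f^{in}$, and inherits the bounds on $\norm{f_\varepsilon(t)}_\infty$ and on the second moment.

The bound on the second moment implies that $\rho_\varepsilon(t)\rightharpoonup\rho(t)$ and $J_\varepsilon(t)\rightharpoonup J(t)$ weakly in $L^{5/4}$. Convolution with $K$ is bounded from $L^{5/4}$ to $W^{1,5/4}_{loc}$, hence compact into $L^1_{loc}$. The self-consistent fields therefore converge in $L^1_{loc}(\Omega)$ for every $t$, and in $L^1_{loc}([0,\infty)\times\Omega)$ by dominated convergence. Since $f_\varepsilon$ converges weakly-$*$ in $L^\infty$, every term in the weak formulation passes to the limit.\qed

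\begin{thebibliography}{99}
\bibitem{Ar} A.~A. Arsenev, \emph{Existence in the large of a weak solution of Vlasov's system of equations}, Zh. Vychisl. Mat. i Mat. Fiz. 15 (1975), 136--147.
\bibitem{BGIJ} I.~Ben-Porat, A.~Gagnebin, M.~Iacobelli and J.~Junn\'e, \emph{Propagation of velocity moments for the magnetized Vlasov--Poisson system with space-time dependent magnetic fields}, arXiv:2510.22753 (2025).
\bibitem{BMS} N.~Besse, N.~J. Mauser and E.~Sonnendr\"ucker, \emph{Numerical approximation of self-consistent Vlasov models for low-frequency electromagnetic phenomena}, Int. J. Appl. Math. Comput. Sci. 17 (2007), 361--374.
\bibitem{DL} R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.
\bibitem{Do} R.~L. Dobrushin, \emph{Vlasov equations}, Funct. Anal. Appl. 13 (1979), 115--123.
\bibitem{LP} P.-L. Lions and B.~Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991), 415--430.
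\bibitem{Lo} G.~Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density}, J. Math. Pures Appl. 86 (2006), 68--79.
\bibitem{OA} OpenAI, \emph{Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system}, preprint, github.com/openai/math (2026).
\bibitem{Pa} C.~Pallard, \emph{Moment propagation for weak solutions to the Vlasov--Poisson system}, Comm. Partial Differential Equations 37 (2012), 1273--1285.
\bibitem{Pf} K.~Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992), 281--303.
\bibitem{RS} P.-A. Raviart and E.~Sonnendr\"ucker, \emph{A hierarchy of approximate models for the Maxwell equations}, Numer. Math. 73 (1996), 329--372.
\bibitem{Re21} A.~Rege, \emph{The Vlasov--Poisson system with a uniform magnetic field: propagation of moments and regularity}, SIAM J. Math. Anal. 53 (2021), 2452--2475.
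\bibitem{Re23} A.~Rege, \emph{Propagation of velocity moments and uniqueness for the magnetized Vlasov--Poisson system}, Comm. Partial Differential Equations 48 (2023), 386--414.
\bibitem{Sc} J.~Schaeffer, \emph{Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions}, Comm. Partial Differential Equations 16 (1991), 1313--1335.
\bibitem{See} M.~Seehafer, \emph{Existence results for plasma physics models containing a fully coupled magnetic field}, doctoral thesis, Universit\"at Bayreuth.
\bibitem{Se18} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.
\bibitem{Se19} D.~Serre, \emph{Compensated integrability. Applications to the Vlasov--Poisson equation and other models in mathematical physics}, J. Math. Pures Appl. 127 (2019), 67--88.
\bibitem{Wa} Z.~Wang, \emph{A critical density estimate for the Vlasov--Poisson system: energy conservation and moment propagation}, arXiv:2607.26840 (2026).
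\bibitem{Wu} J.~Wu, \emph{Moment propagation for the Vlasov--Poisson system with gyroscopic forces, velocity diffusion, and specular reflection}, arXiv:2610.21745 (2026).
\end{thebibliography}

\end{document}
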